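# How slowly can damped waves decay on a flat torus or a rectangle?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schrödinger observability forces the norm of a damped wave to decay like $t^{-1/2}$. Anantharaman and Léautaud asked whether this rate is optimal on the torus, where the slowest known rate for a bounded damping was $t^{-2/3}$. We show that on a flat two-torus neither exponent is the right one. Every bounded damping that is bounded below on an open set gives decay $t^{-1/2-\delta}$, with an explicit $\delta>0$ depending only on that set. On the other hand, some Hölder continuous dampings give decay slower than $t^{-2/3}$ by a power of $t$. For boundary damping on an arbitrary open part of the boundary of a rectangle we prove the rate $t^{-1/2}$, which is optimal in that class. This closes the gap left by Paunonen, Seifert and Vanspranghe.

## 1. Introduction

Let $0\le b\in L^\infty$. We consider interior damping on a flat torus $\mathbb T=\mathbb R^2/\Lambda$,
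$$
\partial_t^2w-\Delta w+b\,\partial_tw=0, \tag{I}
$$
and boundary damping on a rectangle $\Omega\subset\mathbb R^2$,
$$
\partial_t^2w-\Delta w=0,\qquad \partial_nw=-b\,\partial_tw\ \text{ on }\partial\Omega. \tag{B}
$$
Let $E(t)=\frac12\int(|\nabla w|^2+|\partial_tw|^2)$. We call $\gamma\in(0,1]$ a *decay exponent* for $b$ if $E(t)^{1/2}\le Ct^{-\gamma}$ for all data in the unit ball of the domain of the generator.

For $\lambda>0$, let $R_b(\lambda)$ be the $L^2\to L^2$ norm of the inverse of the stationary operator $P(\lambda)$. For (I) this operator is $-\Delta-\lambda^2+i\lambda b$. For (B) it is $-\Delta-\lambda^2$ with the boundary condition $\partial_nu=-i\lambda bu$. In all cases below $P(\lambda)$ is invertible, and
$$
\gamma\text{ is a decay exponent}\iff R_b(\lambda)=O(\lambda^{1/\gamma-1})\quad(\lambda\to\infty). \tag{1}
$$
When this holds, every classical solution satisfies $E(t)=o(t^{-2\gamma})$. These facts follow from the Borichev–Tomilov theorem [BT]. See [AL, Proposition 2.4] for (I), and [KW2] and [PSV, §7.1] for (B).

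### Previous results

Anantharaman and Léautaud [AL] proved that, for bounded damping operators, Schrödinger observability gives $\gamma=1/2$. By [BZ], this applies to every nonzero bounded damping on $\mathbb T$. Their open question (3) asks whether $1/2$ is optimal, in particular on the torus. Kleinhenz [Kl] posed the problem of finding a damping that attains it.

Deng [De] recently proved that $R_b(\lambda)=o(\lambda)$ for every nonzero bounded damping on the standard torus. The proof is by compactness and gives no gain in the exponent. To my knowledge this is the best general bound.

For the indicator function of a strip, the exact exponent is $2/3$ (Nonnenmacher's appendix to [AL], and Stahn [St]). Larger exponents are known under assumptions on the regularity, vanishing rate and support of $b$ [AL, DK, Su, DKP, AK]. On the torus, exact exponents below $2/3$ were known only for unbounded dampings [KW1].

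For (B), the damping operator is not admissible. Paunonen, Seifert and Vanspranghe [PSV] developed a theory of such operators and deduced $E(t)=o(t^{-2/3+\varepsilon})$ when $b$ is bounded below on an open subset of $\partial\Omega$. They left open the rate $o(t^{-1})$ that Schrödinger observability suggests. That rate was known in special configurations with damping along whole walls; see [Wa] and [PSV, §1.2].

### New results

For a nonempty open set $\omega\subset\mathbb T$, let $N(\omega)$ be the number of unoriented directions of geodesics that miss $\omega$. This number is finite. Indeed, non-closed geodesics are dense, and the complement of a closed geodesic of length $\ell$ is a cylinder of width $|\mathbb T|/\ell$.

**Theorem 1 (a power better than $t^{-1/2}$).** Let $0\le b\in L^\infty(\mathbb T)$ be bounded below by a positive constant on $\omega$, and let $N=N(\omega)\ge1$. Then, for large $\lambda$,
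$$
R_b(\lambda)\le C\lambda^{2N/(2N+1)}\log\lambda .
$$
Hence every $\gamma<\frac{2N+1}{4N+1}$ is a decay exponent for (I).

No regularity of $b$ is assumed. If $\omega$ contains a closed geodesic, we obtain every $\gamma<3/5$. The omitted case $N=0$ is that of geometric control, where decay is exponential.

**Theorem 2 (a power slower than $t^{-2/3}$).** There are absolute constants $c,\alpha>0$ with the following property. If some geodesic misses $\overline\omega$, then there are $b\in C^{\alpha}(\mathbb T)$, with $0\le b\le1$ and $b=1$ on $\omega$, and a sequence $\lambda_j\to\infty$ such that
$$
R_b(\lambda_j)\ge\lambda_j^{1/2+c}.
$$

Let $\gamma_*(\omega)$ be the supremum of the exponents valid for all bounded dampings that are bounded below on $\omega$. Whenever some geodesic misses $\overline\omega$, Theorems 1 and 2 give
$$
\frac12<\frac{2N+1}{4N+1}\le\gamma_*(\omega)\le\frac{2}{3+2c}<\frac23 .
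$$

The effect in Theorem 2 needs both variables.

**Theorem 3.** On $(\mathbb R/2\pi\mathbb Z)^2$, every nonzero bounded damping $b=b(x)\ge0$ satisfies $R_b(\lambda)=O(\lambda^{1/2})$. Thus $2/3$ is a decay exponent, and the strip example shows that it is optimal in this class.

Boundary damping, in contrast, can be exactly as slow as $t^{-1/2}$.

**Theorem 4.** Let $0\le b\in L^\infty(\partial\Omega)$ be bounded below by a positive constant on a nonempty open set $\mathcal O\subset\partial\Omega$. Then $R_b(\lambda)=O(\lambda)$, and every classical solution of (B) satisfies $E(t)=o(t^{-1})$. If $b$ is bounded below on one side and vanishes on the others, no $\gamma>1/2$ is a decay exponent.

I do not determine the exact value of $\gamma_*(\omega)$, or whether it stays away from $1/2$ as $\omega$ shrinks. Unlike Deng's qualitative theorem, Theorem 1 requires an open damped set.

Throughout, $\|\cdot\|$ is the $L^2$ or Hilbert norm, $\lambda$ is large, and constants in $\lesssim$ do not depend on $\lambda$.

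## 2. A two-sided Hautus test

Let $A\ge0$ be self-adjoint with compact resolvent on a Hilbert space $H$, and let $V=\operatorname{dom}A^{1/2}$. Let $D$ be a bounded operator from another Hilbert space into $V^*$. The operator
$$
P(\lambda)=A-\lambda^2+i\lambda DD^*:V\to V^*
$$
is a compact perturbation of a coercive operator, so it is invertible if it is injective. Taking imaginary parts gives
$$
P(\lambda)u=f\in H\quad\Longrightarrow\quad\lambda\|D^*u\|^2\le\|f\|\,\|u\|, \tag{2}
$$
and the same holds for $P(\lambda)^*$.

In our problems $D^*u$ is $\sqrt b\,u$ or $\sqrt b\,u|_{\partial\Omega}$. By (2), a nonzero element of the kernel is an eigenfunction of $A$ with $D^*u=0$. This is excluded on $\mathbb T$ by analyticity, and on $\Omega$ by (3) below.

**Lemma 5.** Suppose $P(\lambda)$ is invertible, and put $R=\|P(\lambda)^{-1}\|_{H\to H}$. Let
$$
\kappa=\inf\Big\{\|f\|+\lambda\|D^*u\|^2+\lambda^{-1}\|h\|^2:\ u\in V,\ \|u\|=1,\ f\in H,\ (A-\lambda^2)u=f+Dh\Big\}.
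$$
Then $\frac14\le\kappa R\le3$.

*Proof.* If $Pu=f$ and $\|u\|=1$, take $h=-i\lambda D^*u$. By (2), $\kappa\le3\|f\|$. Hence $\kappa R\le3$.

Conversely, (2) for $P^*$ gives $\|P^{-1}D\|=\|D^*(P^*)^{-1}\|\le(R/\lambda)^{1/2}$. Let $(u,f,h)$ be a competitor with value $k$. Since $Pu=f+D(h+i\lambda D^*u)$, we get $1\le Rk+(2Rk)^{1/2}$. Thus $Rk\ge1/4$. ∎

The point of the lemma is that $h$ need not satisfy the feedback law $h=-i\lambda D^*u$.

## 3. Boundary damping: proof of Theorem 4

Let $\Omega=(0,a_1)\times(0,a_2)$, let $A$ be the nonnegative Neumann Laplacian, and let $\mathrm{tr}$ be the boundary trace. We use the Hautus form of the Schrödinger observability theorem of Tenenbaum and Tucsnak [TT] (see [PSV, §7.2]):
$$
\|v\|\lesssim\|(A-\lambda^2)v\|+\|v\|_{L^2(\mathcal O)},\qquad v\in\operatorname{dom}A,\ \lambda\in\mathbb R. \tag{3}
$$
As in [CPSST, PSV], we subtract a lift of the boundary data. The gain comes from using a lift at distance $1$ from the spectrum, rather than at distance of order $\lambda$.

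We claim that $z=(A-\lambda^2-i)^{-1}\mathrm{tr}^*h$ satisfies
$$
\|z\|+\|\mathrm{tr}\,z\|\lesssim\|h\|_{L^2(\partial\Omega)}. \tag{4}
$$
In the product cosine basis, the resolvent has eigenvalues
$$
q_{kl}=\big((\pi k/a_1)^2+(\pi l/a_2)^2-\lambda^2-i\big)^{-1}.
$$
Since $|l^2-x^2|\ge(l-x)^2$ for $l,x\ge0$, we have $\sup_{\mu\in\mathbb R}\sum_{l\ge0}(1+|l^2-\mu|)^{-1}<\infty$. So the row and column sums of $(|q_{kl}|)$ are uniformly bounded.

Write the map $h\mapsto\mathrm{tr}\,z$ in the cosine bases of the four sides. A block between equal or opposite sides is diagonal, with entries bounded by a constant times these sums. A block between adjacent sides has entries $O(|q_{kl}|)$ and is bounded by Schur's test. Finally, $\|z\|^2=|\operatorname{Im}\langle h,\mathrm{tr}\,z\rangle|$. This proves (4).

Now let $P(\lambda)u=f$ and $\|u\|=1$. Take $h=-i\lambda b\,\mathrm{tr}\,u$. By (2),
$$
\|h\|+\|u\|_{L^2(\mathcal O)}\lesssim(\lambda\|f\|)^{1/2}.
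$$
We have $(A-\lambda^2)(u-z)=f-iz\in L^2$. Applying (3) to $u-z$ and using (4) gives $1\lesssim\|f\|+(\lambda\|f\|)^{1/2}$. Hence $R_b(\lambda)\lesssim\lambda$.

For optimality, let the damped side be $y=0$ and take
$$
u=\cos(\pi kx/a_1)\sin(\pi y/2a_2),\qquad\lambda^2=(\pi k/a_1)^2+(\pi/2a_2)^2.
$$
Then $D^*u=0$ and $(A-\lambda^2)u=\mathrm{tr}^*\partial_nu$, where $\partial_nu$ is uniformly bounded and supported on that side. Lemma 5 gives $R_b(\lambda)\gtrsim\lambda$ along this sequence. ∎

## 4. A one-dimensional lemma and the proof of Theorem 3

The next lemma says that confining a wave requires a definite force on an interval where the wave is rarely small. It is a quantitative substitute for the fact, used in [De], that $v''=0$ almost everywhere on $\{v=0\}$.

We use the classical truncation $v_r=v\min(1,r/|v|)$. Writing $v$ in polar form where $|v|>r$ shows that
$$
\operatorname{Re}\big(v'\,\overline{v_r'}\big)\ge|v'|^2\mathbf 1_{\{|v|\le r\}}\quad\text{a.e.} \tag{5}
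$$

**Lemma 6.** Let $v\in H^2(s_0,s_1)$ with $s_1-s_0\le w$, and let $\mu\in\mathbb R$. Put
$$
\phi=v''+\mu v,\qquad M=\max|v|>0,\qquad Q=(|v'|^2+\mu_+|v|^2)^{1/2}.
$$
Suppose that $|v(s_0)|,|v(s_1)|\le M/2$ and $Q(s_0)\le\frac M4\max(w^{-1},\sqrt{\mu_+})$. Then there is an interval $I\subset[s_0,s_1]$ such that
$$
\int_I|\phi|\ge\frac M{4w},\qquad|\{s\in I:|v(s)|\le r\}|\le\frac{48w}{M}\,r\quad\text{for all }r>0.
$$

*Proof.* The second bound is trivial for $r>M/4$, so assume $r\le M/4$.

Suppose first that $\mu<0$. After multiplying by a unimodular constant, $v(s_*)=M$ at some point $s_*$. Let $I$ be the component of $\{\operatorname{Re}v>M/2\}$ containing $s_*$. On $I$ we have $-(\operatorname{Re}v)''\le|\phi|$, and $\operatorname{Re}v=M/2$ at the endpoints. The Green function of $I$ is at most $w/4$, so $M/2\le\frac w4\int_I|\phi|$. The sublevel set is empty.

Now suppose that $\mu\ge0$. Then $(Q^2)'=2\operatorname{Re}(\overline{v'}\phi)$, so $|Q'|\le|\phi|$. Moreover,
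$$
T:=\max Q\ge\max\big(M/2w,\ \sqrt\mu\,M\big)\ge2Q(s_0).
$$
Hence there is an interval $I$, with right endpoint at a maximum of $Q$, such that $\int_I|\phi|=T/2$. On $I$ we have $Q\ge T/2$. Where also $|v|\le r$, it follows that $|v'|^2\ge T^2/8$. By (5) and integration by parts,
$$
\frac{T^2}8\,|\{s\in I:|v|\le r\}|\le2rT+r\int_I|v''|\le r\Big(\frac52T+\mu Mw\Big)\le\frac{6rwT^2}M.\qquad∎
$$

**Proof of Theorem 3.** Expand in Fourier series in $y$. It suffices to consider $-v''-\mu v+i\lambda bv=f$ on the circle, with $\|v\|=1$, and to prove $\varepsilon:=\|f\|\gtrsim\lambda^{-1/2}$ uniformly in $\mu\in\mathbb R$.

We may assume $\varepsilon\le r:=\lambda^{-1/2}$. For $\phi=v''+\mu v=i\lambda bv-f$, taking imaginary parts as in (2) gives
$$
\lambda\int b|v|^2\le\varepsilon,\qquad\int|\phi||v|\le2\varepsilon,\qquad\|\phi\|\lesssim(\lambda\varepsilon)^{1/2}.
$$
Integrating (5) over the circle yields
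$$
\int_{|v|\le r}|v'|^2\le\mu_+r\|v\|_{L^1}+2\varepsilon\lesssim(1+\mu_+)r.
$$
Choose $b_0>0$ so that $\{b\ge b_0\}$ has positive measure. The part of this set where $|v|>r$ has measure at most $\varepsilon/b_0=o(1)$. So there is a point $s_0$ with $|v(s_0)|\le r$ and $Q(s_0)^2\lesssim(1+\mu_+)r$.

Since $\max|v|\gtrsim1$, Lemma 6 applies on $[s_0,s_0+2\pi]$. Splitting $I$ according to whether $|v|\le r$, we get
$$
1\lesssim\int_I|\phi|\lesssim\|\phi\|\,r^{1/2}+\varepsilon/r\lesssim(\varepsilon\lambda^{1/2})^{1/2}+\varepsilon\lambda^{1/2}.\qquad∎
$$

## 5. Proof of Theorem 1

Let $\mathcal K$ be the compact set of pairs $(x,\theta)\in\mathbb T\times S^1$ whose geodesic misses $\omega$. Let $\mathcal D$ be the set of the $2N$ unit vectors $\theta$ that occur.

We use the standard semiclassical elliptic and propagation estimates [DZ, Theorems E.33 and E.47] in the following form. If $a\in C^\infty(\mathbb T\times\mathbb R^2)$ vanishes near $\mathcal K$ and is constant for large $|\xi|$, then
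$$
\|a(x,-i\nabla/\lambda)u\|\lesssim\|u\|_{L^2(\omega)}+\lambda^{-1}\|(\Delta+\lambda^2)u\|+\lambda^{-1}\|u\|. \tag{6}
$$
They apply because a geodesic that meets $\omega$ does so in both time directions.

We also need a sublevel estimate.

**Lemma 7.** For a nonzero sum $p(z)=\sum_{\theta\in\mathcal D}c_\theta e^{i\theta\cdot z}$ and $r>0$,
$$
|\{z\in\mathbb R^2:|z|\le1,\ |p(z)|\le r\}|\le C_{\mathcal D}\big(r/\max|c_\theta|\big)^{1/N}.
$$

*Proof.* Normalize $\max|c_\theta|=1$. Suppose all derivatives of $p$ of order at most $N$ vanish at $z$. Applying powers of $\partial_1\pm i\partial_2$ gives
$$
\sum_\theta c_\theta e^{i\theta\cdot z}(\theta_1+i\theta_2)^k=0\qquad(|k|\le N).
$$
This is impossible by the Vandermonde determinant.

By compactness, finitely many product neighbourhoods cover the pairs $(c,z)$ such that, on each, a fixed directional derivative of $\operatorname{Re}p$ or $\operatorname{Im}p$ of order $k\le N$ is bounded away from zero. If $k=0$, the sublevel set there is empty for small $r$. If $k\ge1$, apply on parallel segments the van der Corput bound $|\{|f|\le r\}|\le C_kr^{1/k}$, valid for real $f$ with $|f^{(k)}|\ge1$ on an interval. ∎

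Let $P(\lambda)u=f$ and $\|u\|=1$. Put
$$
g=(\Delta+\lambda^2)u=i\lambda bu-f,\qquad G=\max\big(1,(\lambda\|f\|)^{1/2}\big).
$$
If $G>\lambda^{1/6}$, then $\|f\|>\lambda^{-2/3}$, which is enough. So assume $G\le\lambda^{1/6}$. By (2),
$$
\|g\|\lesssim G,\qquad\|u\|_{L^2(\omega)}\lesssim G/\lambda,\qquad\int|g||u|\le2G^2/\lambda. \tag{7}
$$

**Step 1: $u$ is close to a sum of $2N$ beams.** Fix $x_0\in\omega$. For $\theta\in\mathcal D$, cut the torus along the closed geodesic $x_0+\mathbb R\theta$. This gives coordinates
$$
x=x_0+s\theta^\perp+t\theta,\qquad(s,t)\in(0,w)\times\mathbb R/\ell\mathbb Z,
$$
where $w$ and $\ell$ depend on $\theta$.

Choose a smooth $\chi_\theta(s)$ that vanishes within some distance $\delta>0$ of $\{0,w\}$ and equals $1$ near all $s$ whose geodesic misses $\omega$. Choose $\beta_\theta\in C_c^\infty(\{|\xi-\theta|<1/2\})$, equal to $1$ near $\theta$, with pairwise disjoint supports. Set $u_\theta=\chi_\theta\,\beta_\theta(-i\nabla/\lambda)u$.

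Apply (6) to $1-\sum\chi_\theta\beta_\theta$ and to the symbols occurring in $[\Delta,\chi_\theta]\beta_\theta(-i\nabla/\lambda)$. This gives
$$
\Big\|u-\sum_\theta u_\theta\Big\|\lesssim G/\lambda,\qquad\|(\Delta+\lambda^2)u_\theta\|\lesssim G.
$$

Write $u_\theta=\sum_\nu v_{\theta,\nu}(s)e^{i\nu t}$, where $\nu\in\frac{2\pi}\ell\mathbb Z\cap[\lambda/2,3\lambda/2]$. For $v$ compactly supported in $(0,w)$ and $\mu\in\mathbb R$,
$$
\|v'\|_\infty+(1+|\mu|)^{1/2}\|v\|_\infty\lesssim\|v''+\mu v\|. \tag{8}
$$
To see this, convolve with $e^{i\sqrt\mu|s|}/(2i\sqrt\mu)$, where $\operatorname{Im}\sqrt\mu\ge0$, and use $\|v\|_\infty\le w\|v'\|_\infty$. The case $\mu=0$ follows by continuity.

Let $\nu_\theta$ be a frequency nearest to $\lambda$. By (8) with $\mu=\lambda^2-\nu^2$ and Cauchy–Schwarz,
$$
\sum_{\nu\ne\nu_\theta}\|v_{\theta,\nu}\|_\infty\lesssim G\Big(\sum_{\nu\ne\nu_\theta}\frac1{|\lambda^2-\nu^2|}\Big)^{1/2}\lesssim G\Big(\frac{\log\lambda}\lambda\Big)^{1/2}.
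$$
Put $F_\theta=v_{\theta,\nu_\theta}(s)e^{i\nu_\theta t}$ and $F=\sum_\theta F_\theta$. For a suitable constant $C_0\ge1$ we obtain
$$
u=F+r_1+r_2,\qquad\|r_1\|_\infty\le\tau:=C_0G\Big(\frac{\log\lambda}\lambda\Big)^{1/2},\qquad\|r_2\|\lesssim G/\lambda. \tag{9}
$$
Also, (8) gives $\|\nabla F_\theta-i\lambda\theta F_\theta\|_\infty\lesssim G$. Therefore
$$
F(x+z/\lambda)=\sum_\theta F_\theta(x)e^{i\theta\cdot z}+O(G/\lambda),\qquad|z|\le1. \tag{10}
$$

**Step 2: a strip carrying a definite force.** By (9), some $\theta$ has $\|F_\theta\|\gtrsim1$. Fix it, and put
$$
v(s)=\frac1\ell\int_0^\ell u(s,t)e^{-i\nu_\theta t}\,dt,\qquad\mu=\lambda^2-\nu_\theta^2=O(\lambda).
$$
Then $|v''+\mu v|\le\ell^{-1}\int_0^\ell|g(s,t)|\,dt$. We claim that
$$
\|v-v_{\theta,\nu_\theta}\|\lesssim G/\lambda. \tag{11}
$$
Abbreviating the multiplier by $\beta_\theta$, write $u-u_\theta=(1-\chi_\theta)\beta_\theta u+(1-\beta_\theta)u$. The first term is bounded by (6). The second contributes only through frequencies $k$ with $k\cdot\theta=\nu_\theta$ and $|k\cdot\theta^\perp|\gtrsim\lambda$. For these, $|k|^2-\lambda^2\gtrsim\lambda^2$, so the contribution is $O(G/\lambda^2)$. This proves (11).

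On $(0,\delta)$ and $(w-\delta,w)$ we therefore have $\|v\|\lesssim G/\lambda$ and $\|v''\|\lesssim G$. By interpolation, $\|v'\|\lesssim G\lambda^{-1/2}$ there. Each of these two intervals thus contains a point where $|v|+|v'|=o(1)$. Between these points, $\max|v|\gtrsim1$.

Lemma 6 now gives a strip $S=I\times\mathbb R/\ell\mathbb Z$ with
$$
\int_S|g|\gtrsim1,\qquad|\{s\in I:|v|\le r\}|\lesssim r. \tag{12}
$$
By (11) and Chebyshev's inequality, for $r\ge\tau$,
$$
|\{x\in S:|F_\theta|\le r\}|\lesssim r+\frac{G^2}{\lambda^2r^2}\lesssim r.
$$
Summing over dyadic $r$ yields
$$
\int_S\min(1,\tau/|F_\theta|)\lesssim\tau\log\lambda. \tag{13}
$$

**Step 3: $u$ is rarely small in this strip.** Let $Z=\{x\in S:|F(x)|\le3\tau\}$. By translation invariance,
$$
\pi|Z|=\int_{\mathbb T}|\{|z|\le1:x+z/\lambda\in Z\}|\,dx.
$$
Points $x\notin S$ contribute $O(1/\lambda)$. For $x\in S$, use (10) and Lemma 7. With Hölder's inequality and (13), we get
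$$
|Z|\lesssim\lambda^{-1}+\int_S\min(1,\tau/|F_\theta|)^{1/N}\lesssim(\tau\log\lambda)^{1/N}.
$$
By (9), the set $\{x\in S:|u|\le\tau\}$ lies in $Z\cup\{|r_2|>\tau\}$, and $|\{|r_2|>\tau\}|\lesssim1/\lambda$. So (7) and (12) give
$$
1\lesssim\int_{S\cap\{|u|\le\tau\}}|g|+\frac1\tau\int|g||u|\lesssim G(\tau\log\lambda)^{1/(2N)}+\frac{G^2}{\lambda\tau}.
$$
The last term tends to zero. Hence $G^{2N+1}\gtrsim\lambda^{1/2}(\log\lambda)^{-3/2}$. In particular $G>1$, and
$$
\lambda\|f\|=G^2\gtrsim\lambda^{1/(2N+1)}/\log\lambda.\qquad∎
$$

## 6. Proof of Theorem 2

Lemma 5 allows us to construct the wave first and choose the damping afterwards.

**Proposition 8.** There are absolute constants $c\in(0,1/6)$ and $C$ such that, along a sequence $\lambda\to\infty$, there are functions $u\in H^2(\mathbb R\times\mathbb R/2\pi\mathbb Z)$ with the following properties. They satisfy $\|u\|=1$ and are supported in $\{|x|\le\lambda^{-c}\}$. Both $u$ and $g=(\Delta+\lambda^2)u$ have Lipschitz constant at most $\lambda^C$, and
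$$
\int\big(|u||g|+\lambda^{-1}|g|^2\big)\le\lambda^{-1/2-3c}. \tag{14}
$$

**Deduction of Theorem 2.** A geodesic missing $\overline\omega$ is closed. It has a flat cylindrical neighbourhood whose closure misses $\overline\omega$. Choose a smooth $b_0$ with $0\le b_0\le1$, equal to $1$ on $\omega$ and to $0$ on this cylinder.

Rescaling Proposition 8 to the circumference of the cylinder changes only constants. Take a sparse subsequence $(\lambda_j,u_j,g_j)$, and translate the $u_j$ so that their supports are disjoint subsets of the cylinder. Define
$$
b_j=\lambda_j^{-c}\frac{|g_j|}{1+|g_j|+\lambda_j|u_j|},\qquad b=b_0+\sum_{j\ge1}b_j.
$$
We have $0\le b_j\le\lambda_j^{-c}$ and $\operatorname{Lip}b_j\lesssim\lambda_j^{C+1}$. So $\|b_j\|_{C^\alpha}\lesssim\lambda_j^{-c/2}$ for a small absolute $\alpha>0$. For a sufficiently sparse subsequence, $b\in C^\alpha$ and $0\le b\le1$.

Write $g_j=\sqrt b\,h_j$, with $h_j=0$ where $g_j=0$. Since $b=b_j$ on $\operatorname{supp}u_j$,
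$$
\lambda_j\int b|u_j|^2\le\int|u_j||g_j|,\qquad
\lambda_j^{-1}\|h_j\|^2=\lambda_j^{c-1}\int|g_j|\big(1+|g_j|+\lambda_j|u_j|\big).
$$
By (14), both quantities are $O(\lambda_j^{-1/2-2c})$. Lemma 5 with $f=0$ gives $R_b(\lambda_j)\gtrsim\lambda_j^{1/2+2c}$. ∎

**Idea of the construction.** Confining a beam to a strip by rounding off the corners of its profile gives $\lambda^{-1/2}$ in (14). We spread the confining force over a wider layer, which reduces $\|g\|$. To keep $\int|u||g|$ small, we add free waves that cancel the beam to high order on an array of small spots, and we apply the force there. We then remove the added waves by forces placed on the nodal lines of a slowly varying reference beam. This last step is suggested by holography and by the Borrmann effect, in which absorbers placed at nodes absorb little.

### Proof of Proposition 8

**Step 0: parameters.** Let $q$ be a large integer and $K=q^4$. Let $J\ge8$ be a large absolute constant, fixed in Step 5. Put
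$$
m_{j\sigma}=j^2K^2+2j\sigma,\qquad1\le j\le6,\quad\sigma\in\{0,\pm1\}.
$$
Dirichlet's simultaneous approximation theorem, applied to the 18 numbers $K^J\sqrt{m_{j\sigma}}/2\pi$, gives a multiple $L$ of $K^J$ such that
$$
K^J\le L\le K^{J+36},\qquad L\sqrt{m_{j\sigma}}\in2\pi\mathbb Z+O(K^{-2}). \tag{15}
$$
Set
$$
n=\lceil L^2q^{1/3}\rceil,\qquad\lambda^2=n^2+2n\varepsilon^2,\qquad X=\sqrt{2n}\,x,
$$
where $\varepsilon\in[\pi/2L,\pi/L]$ is chosen in Step 2. Define
$$
\mathcal L=\frac{\Delta+\lambda^2}{2n}=\partial_X^2+\frac{\partial_y^2+n^2}{2n}+\varepsilon^2,\qquad\mathcal H=e^{-iny}\mathcal Le^{iny}.
$$
On the mode $e^{-imy}$, the operator $\mathcal H$ acts as $\partial_X^2+k_m^2$, where
$$
k_m^2=m-\frac{m^2}{2n}+\varepsilon^2=m+O(K^6/L^2)\qquad(|m|\le2K^3).
$$
Take $k_m>0$ for $m>0$, and $\operatorname{Im}k_m>0$ for $m<0$.

Until Step 6, integrals are in the variables $(X,y)$. We call $\int(|u||\mathcal Lu|+|\mathcal Lu|^2)$ the *cost* of $u$. We shall construct $u$ with
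$$
\operatorname{supp}u\subset\{|X|\le9L\},\qquad\int|u|^2\gtrsim L^3,\qquad\operatorname{cost}(u)\lesssim1/q. \tag{16}
$$
The operator $\mathcal L$ is real, so the cost of $\operatorname{Re}(Ue^{iny})$ is at most $\int(|U||\mathcal HU|+|\mathcal HU|^2)$.

**Step 1: the confining force.** Let $\rho(\xi)$ be the multiple of $\cos^{2q^2}(\xi/2)$ with mean $1$. It is a trigonometric polynomial of degree $q^2$. Its Fourier coefficients are nonnegative and sum to $\rho(0)\lesssim q$. At distance at least $q^{-5/6}$ from $2\pi\mathbb Z$, it is smaller than any power of $1/q$.

Let
$$
a(X)=K^{-1}\cos(X/K)\min(1,KX)\quad\text{for }0\le X\le\pi K/2,
$$
and $a=0$ elsewhere. This function is Lipschitz, and its supremum and total variation are $O(1/K)$. Define
$$
f(X,y)=a(X)\rho(KX)\rho(K^2y)\rho(y)=\sum_{|m|\le K^3}f_m(X)e^{-imy}.
$$
Since $q^2<K^2$, we have $f_0=a(X)\rho(KX)$. Expanding $\rho$ and integrating by parts gives $\int f_0\,dX=1+O(q/K^2)$. Hence
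$$
f\ge0,\qquad\|f\|_{L^1}\lesssim1,\qquad\|f\|_\infty\lesssim q^3/K=1/q. \tag{17}
$$

**Step 2: the response to the force.** For $X\le L$ put
$$
U_0(X)=\int_{-\infty}^X\frac{\sin\varepsilon(X-X')}{\varepsilon}f_0(X')\,dX'.
$$
The derivative $U_0'(L)=\int\cos(\varepsilon(L-X'))f_0(X')\,dX'$ is positive at $\varepsilon=\pi/2L$ and negative at $\varepsilon=\pi/L$. Choose $\varepsilon$ so that it vanishes, and extend $U_0$ evenly about $X=L$. Then $U_0$ is supported in $[0,2L]$, satisfies $U_0\gtrsim L$ on $[L/4,L/2]$, and solves $\mathcal HU_0=f_0(X)+f_0(2L-X)$. Moreover,
$$
U_0(X)=K\big(1-\cos(X/K)\big)+O(q/K),\qquad0\le X\le\pi K/2. \tag{18}
$$
Indeed, replacing the kernel by $X-X'$ makes an error $O(K^3/L^2)$. Replacing $\rho$ by $1$ makes an error $O(q/K)$, because $(X-X')a(X')$ has supremum and variation $O(1)$. Dropping the factor $\min(1,KX')$ makes an error $O(1/K)$.

For $m\ne0$ let $E_m(X)=e^{ik_m|X|}/(2ik_m)$, and set
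$$
Y=\sum_{m\ne0}(E_m*f_m)(X)\,e^{-imy}.
$$
Then $\mathcal HY=f-f_0$. For every integer $j$ we have $\|E_m*(ae^{ijK\cdot})\|_\infty\lesssim1/K$, as the following three cases show.

- If $m<0$, use $\|E_m\|_{L^1}\lesssim1$ and $\|a\|_\infty\le1/K$.
- If $m>0$ and $k_m\ge K/2$, use $\|E_m\|_\infty\le1/K$ and $\|a\|_{L^1}\le1$.
- If $m>0$ and $k_m<K/2$, then $k_m\ge1/2$ and $|jK\pm k_m|\ge1/2$. Integrate by parts on each side of $X$.

The Fourier coefficients of the product of the three factors $\rho$ sum to $O(q^3)$. Therefore
$$
\sum_{m\ne0}\|E_m*f_m\|_\infty\lesssim q^3/K=1/q. \tag{19}
$$

**Step 3: cancelling the beam where the force acts.** Let $c_j$, $|j|\le6$, be the Fourier coefficients of $(1-\cos\xi)^6$, rescaled so that $c_0=1$. Put
$$
\Theta(\xi,\tau)=\sum_{|j|\le6}c_je^{i(j\xi-j^2\tau)}.
$$
We have $\partial_\tau\Theta=i\partial_\xi^2\Theta$ and $\Theta(\xi,0)=O(\xi^{12})$. So all derivatives of order at most $5$ vanish at the origin, and $|\Theta|\lesssim(|\xi|+|\tau|)^6$.

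With $d_0=1$ and $d_{\pm1}=-1/2$, define
$$
\begin{aligned}
Z&=K\sum_\sigma d_\sigma e^{i\sigma X/K}\,\Theta(KX-2\sigma y,\ K^2y)\\
&=K\big(1-\cos(X/K)\big)+2K\sum_{j=1}^6\sum_\sigma c_jd_\sigma\cos\big((jK+\sigma/K)X\big)e^{-im_{j\sigma}y}.
\end{aligned}
$$
If $KX$, $K^2y$ and $y$ all lie within $q^{-5/6}$ of $2\pi\mathbb Z$, then $|Z|\lesssim Kq^{-5}=1/q$. Elsewhere $|Z|\lesssim K$, and $f$ is smaller than any power of $1/q$. Hence
$$
\int f|Z|\lesssim1/q. \tag{20}
$$

The function
$$
W=2K\sum_{j=1}^6\sum_\sigma c_jd_\sigma\cos\big(k_{m_{j\sigma}}(X-L)\big)e^{-im_{j\sigma}y}
$$
solves $\mathcal HW=0$ exactly and is even about $X=L$. We have
$$
\sqrt{m_{j\sigma}}=jK+\sigma/K+O(K^{-3}),\qquad L\,|k_{m_{j\sigma}}-\sqrt{m_{j\sigma}}|\lesssim K^{-2}.
$$
By (15), for $0\le X\le\pi K/2$, the arguments of corresponding cosines in $W$ and $Z$ differ by $O(K^{-2})$ modulo $2\pi$. With (18), this gives $U_0+W=Z+O(q/K)$ there.

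Set
$$
U=U_0+W+Y(X,y)+Y(2L-X,y).
$$
This function is even about $X=L$ and solves $\mathcal HU=f(X,y)+f(2L-X,y)$. By (19), $U=Z+O(1/q)$ on $\operatorname{supp}f$. So (17) and (20) show that $\operatorname{Re}(Ue^{iny})$ has cost $O(1/q)$. On $[L/4,L/2]$ it equals $U_0\cos ny+O(K)$, so its square integral there is $\gtrsim L^3$.

It remains to make the support compact. We modify the function for $X>2L$, and reflect the modification about $X=L$.

**Step 4: removing the added waves.** Write $O_*(r)$ for a quantity bounded by $CK^Cr$, with $C$ independent of $q$ and $J$.

For $X\ge2L$ we have $U_0=0$. The modes of $U$ with $m<0$ are $O_*(e^{-(X-2L)/2})$ there, together with their first derivatives. We cut them off on $[2.4L,2.5L]$ at exponentially small cost. What remains is a solution of $\mathcal HW_+=0$ of the form
$$
W_+=\sum_{1\le m\le K^3}\big(\alpha_me^{ik_mX}+\beta_me^{-ik_mX}\big)e^{-imy},\qquad\sum_m(|\alpha_m|+|\beta_m|)\lesssim K.
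$$

Let $B=L^{1/3}$. Let $\zeta$ and $\chi$ be fixed smooth real functions of $X/L$ such that:

- $\zeta$ is supported in $(3L,8L)$ and equals $1$ on $[4L,7L]$;
- $\chi=1$ for $X\le5L$, and $\chi=0$ for $X\ge6L$.

With $\chi'=\partial_X\chi$, put
$$
U_1=B\zeta+\chi W_+,\qquad S=2\chi'\,\partial_XW_+.
$$
Then $\mathcal HU_1=S+O_*(B/L^2)$, with the error supported in $[3L,8L]$. Define the *real* function
$$
V=\frac{2\operatorname{Im}S}B+\frac{p\,\chi\chi'}{B^2},\qquad p=-2\sum_mk_m(|\alpha_m|^2-|\beta_m|^2).
$$
Since $\zeta=1$ on $\operatorname{supp}\chi'$,
$$
iVU_1-S=-\overline S+\frac{\chi(S-\overline S)W_+}B+\frac{ip\chi\chi'}B+\frac{ip\chi^2\chi'W_+}{B^2}. \tag{21}
$$
The $y$-mean of $\chi(S-\overline S)W_+$ equals $-ip\chi\chi'$ plus constant multiples of $\chi\chi'e^{\pm2ik_mX}$. Its non-oscillating part therefore cancels in (21).

Consequently, (21) is a sum of $O_*(1)$ terms $d\,\varphi(X/L)e^{i\xi X-imy}$. Here $\varphi$ belongs to a fixed finite set of smooth functions supported in $[5,6]$, the number $\xi=O_*(1)$ is real, and $|m|\le2K^3$. The terms are of two kinds.

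(a) Either $m<0$, or $m=0$ and $|\xi|\ge1$; the coefficient is $d=O_*(1/L)$. Here $|k_m^2-\xi^2|\ge1/2$. Dividing the term by $k_m^2-\xi^2$ gives a function of size $O_*(1/L)$. Its image under $\mathcal H$ is the original term plus $O_*(L^{-2})$.

(b) We have $m>0$ and $d=O_*(1/(BL))$. Solve the equation for $\partial_X^2+k_m^2$ with this term as right-hand side, taking the solution that vanishes for $X\le5L$. By Duhamel's formula, it and its derivative are $O_*(1/B)$. Cut it off on $[8L,9L]$, which creates an error $O_*(1/(BL))$ there.

Add all these correctors to $U_1$. The resulting function $U_2$ equals $W_+$ near $X=3L$, vanishes for $X\ge9L$, and satisfies
$$
U_2=U_1+O_*(1/B),\qquad\mathcal HU_2=iVU_1+\mathcal E.
$$
On $[3L,8L]$ we have $\mathcal E=O_*(B/L^2)$ and $U_2=O_*(B)$. On $[8L,9L]$ we have $\mathcal E=O_*(1/(BL))$ and $U_2=O_*(1/B)$. Errors of these sizes contribute
$$
O_*(B^2/L+B^{-2})=O_*(1/B)
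$$
to the cost.

**Step 5: moving the remaining force to the nodal lines.** For $J$ large, $|\chi W_+|\le B/2$. On $[4L,7L]$ we can therefore write $U_1=|U_1|e^{i\phi}$, where $\phi$ is smooth, real and periodic in $y$. Its derivatives up to order three are $O_*(1/B)$, hence at most $1$ for $J$ large.

Put $\Phi=ny+\phi$ and $\Gamma=-V|U_1|$. Because $V$ is real,
$$
\operatorname{Re}(iVU_1e^{iny})=\Gamma\sin\Phi,\qquad\operatorname{Re}(U_2e^{iny})=|U_1|\cos\Phi+O_*(1/B). \tag{22}
$$
The function $\Gamma$ is supported in $[5L,6L]$. It and its derivatives up to order three are $O_*(1/L)$.

Choose a smooth $2\pi$-periodic bump $\eta\ge0$ that is even about $\pi/2$ and supported within $B^{-2}$ of $\pi/2+2\pi\mathbb Z$. Arrange that
$$
\int_0^{2\pi}\eta(t)\sin t\,dt=\pi,\qquad\eta\lesssim B^2,\qquad|\eta'|\lesssim B^4.
$$
Then $\eta-\sin$ is orthogonal to $e^{\pm it}$. Hence
$$
\psi(t)=\int_0^t\sin(t-t')\big(\eta(t')-\sin t'\big)\,dt'
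$$
is periodic and solves $\psi''+\psi=\eta-\sin$. It satisfies $|\psi|+|\psi'|\lesssim1$ and $|\psi''|\lesssim B^2$.

For $X\ge3L$ define
$$
u=\operatorname{Re}(U_2e^{iny})+\frac2n\Gamma\,\psi(\Phi).
$$
Direct differentiation gives
$$
\mathcal L\Big(\frac2n\Gamma\psi(\Phi)\Big)=\Gamma\big(\eta(\Phi)-\sin\Phi\big)+O_*\Big(\frac{B^2}{nL}\Big),
$$
with the error supported in $[5L,6L]$. Thus $\mathcal Lu=\Gamma\eta(\Phi)$, up to errors of the sizes handled in Step 4.

On the support of $\Gamma\eta(\Phi)$ we have $|\cos\Phi|\le B^{-2}$, so (22) gives $u=O_*(1/B)$. Since $\partial_y\Phi\ge n/2$ and $\Phi$ increases by $2\pi n$ over one period, $\int_0^{2\pi}\eta(\Phi)\,dy\lesssim1$. Therefore
$$
\|\Gamma\eta(\Phi)\|_{L^1}=O_*(1),\qquad\|\Gamma\eta(\Phi)\|_\infty=O_*(B^2/L)=O_*(1/B).
$$
The total cost in $X\ge3L$ is thus $O_*(1/B)=O(K^{C-J/3})$. Fix $J$ so large that this is $O(1/q)$. Reflecting about $X=L$ proves (16).

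**Step 6: returning to the original variables.** In the variable $x$, the support lies in $|x|\lesssim L/\sqrt n\lesssim q^{-1/6}$. Since $g=2n\mathcal Lu$ and $\lambda\sim n$, (16) gives
$$
\frac{\int(|u||g|+\lambda^{-1}|g|^2)}{\int|u|^2}\lesssim\frac n{qL^3}\lesssim\lambda^{-1/2}q^{-1/2}.
$$
By (15), $\lambda$ is bounded by a fixed power of $q$. After normalizing $u$, the support condition and (14) therefore hold for a sufficiently small absolute $c>0$ and all large $q$.

Finally, $a$ is uniformly Lipschitz. All other prescribed profiles are smooth, and the derivatives used above are bounded by fixed powers of $n$. So $u$ and $g$ have Lipschitz constants at most $\lambda^C$. ∎
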